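# Eventual categoricity for accessible categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Shelah's eventual categoricity conjecture for accessible categories whose morphisms are monomorphisms. In ZFC the conjecture is false, even for a category with amalgamation, chain bounds and a stable independence relation. Assuming a proper class of strongly compact cardinals, it is true for every such category with directed colimits. In particular it then holds for all metric abstract elementary classes. The main step is a continuity theorem for forking independence, in every finite dimension, along directed colimits that need not be unions.

## 1. Introduction

The (internal) *size* $\|M\|$ of an object of an accessible category is the least infinite $\lambda$ such that $M$ is $\lambda^+$-presentable. For large objects this is cardinality in an abstract elementary class (AEC), and density character in a metric AEC [LR, 3.1]. A category is *categorical in* $\lambda$ if it has exactly one object of size $\lambda$ up to isomorphism.

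Lieberman, Rosický and Vasey [LRV1] developed forking for accessible categories whose morphisms are monomorphisms, that is, for $\mu$-AECs. A basic test question for classification theory in this setting is whether eventual categoricity holds. It is asked in [BR, §6], [BGLRV, §6] and [LRV2, Question 1.2]. We prove the following.

**Theorem A.** *Assume there is a proper class of strongly compact cardinals. Let $\mathcal K$ be an accessible category with directed colimits whose morphisms are monomorphisms. If $\mathcal K$ is categorical in a proper class of cardinals, then it is categorical in all sufficiently large cardinals.*

A $\sigma$-accessible category is determined by its $\sigma$-presentable objects. So Replacement gives the usual uniform version. There is a threshold $h$, depending only on $\sigma$ and on the number of morphisms between $\sigma$-presentable objects, such that categoricity in one $\lambda\ge h$ implies categoricity in all $\lambda\ge h$.

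**Corollary.** *Under the same hypothesis, a metric AEC categorical in one sufficiently large density character is categorical in all sufficiently large density characters.*

**Theorem B (ZFC).** *There is an $\aleph_1$-AEC with amalgamation, joint embedding, chain bounds and a stable independence relation which is categorical in an uncountable size $\lambda$ if and only if $\lambda^{\aleph_0}>\lambda$. There is also a large accessible category with no object of uncountable size of cofinality $\omega$.*

Theorem B answers [LRV2, Question 1.2] negatively. It also answers negatively the question of Beke and Rosický whether every large accessible category has objects of all large sizes (see [BR], [LRV2], [LRV3]).

**Previous results.** For AECs, eventual categoricity was derived from strongly compact cardinals by Boney [Bo] when the categoricity cardinal is a successor, extending Makkai–Shelah [MS]. Shelah and Vasey [SV] removed the successor assumption. A recent preprint [O1] gives a proof for AECs in ZFC. These results need directed colimits to be unions, and so do not apply even to Hilbert spaces.

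Beyond AECs, transfer theorems were known for compact or homogeneous metric classes [BY, SU, HH] and for locally $\aleph_0$-multipresentable categories [LRV1, 6.6].

Espíndola's preprints [E1, E2] announce eventual categoricity for accessible categories with directed colimits under cardinal arithmetic hypotheses. I know of no published or independently verified version. The threshold theorem [E2, 4.1], from which [E2] derives its result for accessible categories, is contradicted under CH by the example in [O2]. None of these four preprints is used here.

I do not know whether Theorem A holds in ZFC, or without the restriction to monomorphisms.

**Method.** An element of the colimit of a chain need not lie in, or be approximated by, any member of the chain. The usual finite-character arguments for continuity of forking are therefore unavailable. Theorems 6.1 and 7.3 replace them and are the main new steps.

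The other tools are adapted from known ones: coheirs [MS, BG, LRV1], Poizat's pairs of models [P], limit models and ultrapower arguments [KS], and Shelah's independent systems and atomic models [Sh, SV].

## 2. Proof of Theorem B

Consider structures $X$ with a subset $Y$ and functions $\pi_n:Y\to X$ for $n<\omega$. Write $\pi:Y\to X^\omega$ for the combined map. Let $\mathcal B$ consist of those structures in which either $Y=\emptyset$ or every fibre $\pi^{-1}(s)$, $s\in X^\omega$, is infinite. Morphisms are embeddings.

The class is closed under $\aleph_1$-directed unions. Any subset $A$ of a member lies in a substructure belonging to $\mathcal B$ of cardinality at most $(|A|+2)^{\aleph_0}$. So $\mathcal B$ is an $\aleph_1$-AEC, and hence accessible [BGLRV, §4].

Any structure extends to a member of $\mathcal B$, by adding preimages for $\omega_1$ steps. Since the functions are unary, a union of substructures is a substructure. This gives joint embedding, chain bounds, and disjoint amalgamation over arbitrary substructures.

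Call a square $M_0\subseteq M_1,M_2\subseteq M_3$ independent if $M_1\cap M_2=M_0$. Symmetry, transitivity and existence are clear. Uniqueness follows by amalgamating over $M_1\cup M_2$. The category of arrows and independent squares is the $\aleph_1$-AEC of members of $\mathcal B$ with a predicate for a submodel, so it is accessible. Thus this is a stable independence relation in the sense of [LRV1].

We claim that $\|X\|=|X|$ for uncountable $X\in\mathcal B$. Clearly $X$ is $|X|^+$-presentable. Given $\aleph_0\le\lambda<|X|$, it suffices to write $X$ as a $\lambda^+$-directed union of proper subobjects. This is trivial if $Y=\emptyset$.

Otherwise let $R$ contain exactly one point from each fibre, so that $|R|=|X|^{\aleph_0}=|X|$. For a nonempty substructure $A$ of cardinality at most $\lambda$, let $X_A$ be the least superset of $A$ such that
$$s\in (X_A)^\omega\ \Longrightarrow\ \pi^{-1}(s)\setminus R\subseteq X_A .$$
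Then $X_A$ is a substructure and belongs to $\mathcal B$. It is proper because $X_A\cap R=A\cap R$. The $X_A$ form the required family.

If $\lambda^{\aleph_0}>\lambda$, the only object of size $\lambda$ is therefore the pure set. If $\lambda^{\aleph_0}=\lambda$, there is also one with $Y\ne\emptyset$. The subclass with $Y\neq\emptyset$ gives the second assertion. ∎

## 3. Model completeness

For the rest of the paper, $\mathcal K$ satisfies the hypotheses of Theorem A. By [MP, 3.4.1] there is a faithful functor $E$, from linear orders and embeddings to $\mathcal K$, that preserves directed colimits.

Choose a regular $\sigma$ such that $\mathcal K$ is $\sigma$-accessible and $E(I)$ is $\sigma$-presentable for finite $I$. Let $\mathcal C$ be a skeleton of the $\sigma$-presentable objects. Fix a strongly compact $\kappa$ larger than $\sigma$ and than the number of morphisms of $\mathcal C$.

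The category $\mathcal K$ is equivalent to the category of presheaves on $\mathcal C$ whose category of elements is $\sigma$-filtered [AR, Ch. 2]. So we regard it as the class of models of a many-sorted $L_{\kappa,\kappa}$-sentence, with embeddings as morphisms. Its $\sigma$-directed colimits are unions.

We call an arbitrary directed colimit a *join*, written $\bigvee M_i$. If all $M_i\subseteq N$, the join embeds in $N$ as the least subobject containing them. A chain is *continuous* if it takes joins at limit stages.

**Conventions.** Formulas, types and elementarity refer to $L_{\kappa,\kappa}$. *Short* means of length less than $\kappa$. Ultrafilters are $\kappa$-complete. We use the following standard facts (see [J, Ch. 20], [MS]):

- Łoś's theorem, $\kappa$-compactness and elementary amalgamation hold. Every type is realized in an ultrapower.
- There are ultrafilters $U$ with $|\kappa^U|$ arbitrarily large.
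- The downward Löwenheim–Skolem theorem holds at every $\nu=\nu^{<\kappa}$, and $\kappa$-directed elementary unions are elementary.
- $\rho^{<\kappa}=\rho$ for regular $\rho\ge\kappa$ (Solovay).

A structure is *$\nu$-rich* if it realizes all types in at most $\nu$ variables over its subsets of cardinality at most $\nu$.

**Lemma 3.1.** *Let $\lambda\ge\kappa$.*

1. *$\|M\|\le\lambda$ if and only if $M$ is a join of at most $\lambda$ many $\sigma$-presentable subobjects. In that case $|M|\le\lambda^{<\kappa}\le\lambda^+$. A join of at most $\lambda$ objects of size at most $\lambda$ has size at most $\lambda$.*
2. *If $\lambda>\kappa$, a strictly increasing $\lambda$-chain of objects of size at most $\lambda$ has a join of size exactly $\lambda$. Hence if $\kappa<\lambda\le\|M\|$, the subobjects of size $\lambda$ form a $\lambda^+$-directed cover of $M$, cofinal among those of size at most $\lambda$.*

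*Proof.* (1) A directed colimit of at most $\lambda$ many $\lambda^+$-presentable objects is $\lambda^+$-presentable. Conversely, the joins described form a $\lambda^+$-directed cover of any $M$, so a $\lambda^+$-presentable $M$ is one of them. Closing the generating family to a $\sigma$-directed one gives the bound on $|M|$.

(2) For regular $\lambda$ the join is not $\lambda$-presentable. For singular $\lambda$ it has cardinality at least $\lambda$, and (1) applies. ∎

Faithfulness implies $E(I)\subsetneq E(J)$ when $I\subsetneq J$, since two distinct embeddings of $J$ can agree on $I$. Thus $|E(I)|\ge|I|$ for infinite $I$, and $\|E(I)\|=|I|$ when $|I|>\kappa$.

The object $E(I)$ is the union of the $E(J)$ with $J\subseteq I$ and $|J|<\sigma$. So each element is one of fewer than $\kappa$ "terms" applied to a *support* of size less than $\sigma$. Atomic formulas depend only on the terms and on the order pattern of the supports. In particular $E(I)^U\cong E(I^U)$ naturally.

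Call a linear order *good* if for all short, possibly empty, subsets $A<B$ there is a point strictly between them. Fix a good order $Q$ of cardinality $\kappa$. We write $Q\cdot\alpha$ for the sum of $\alpha$ copies of $Q$.

A sum of good orders indexed by a successor ordinal is good: fill the cut in the first summand meeting $B$, or in the last summand if $B=\emptyset$. By back-and-forth, a partial isomorphism between good orders $I,J$ induces an elementary partial map from $E(I)$ to $E(J)$.

Let $T$ be the theory of $E(Q)$.

**Proposition 3.2.**

1. *Every embedding between models of $T$ is elementary.*
2. *There is a regular $\lambda_*>\kappa$ such that every object of cardinality at least $\lambda_*$ satisfies $T$.*
3. *For each $\nu$, every object of sufficiently large cardinality is $\nu$-rich.*

*Proof.* Take categoricity cardinals $\kappa<\lambda_1<\lambda_2$. We first show that the object of size $\lambda_1$ is existentially closed (e.c.) in all its extensions.

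Suppose not. Taking an ultrapower and applying Lemma 3.1, we find a witnessing extension of size $\lambda_1$. Build a strictly increasing continuous chain $(M_i)_{i<\lambda_1^+}$ of objects of size at most $\lambda_1$, with $\|M_0\|=\lambda_1$, such that $M_i$ is not e.c. in $M_{i+1}$ whenever $\|M_i\|=\lambda_1$. For a suitable $U$ there is an object $M'$ of size $\lambda_2$ with
$$\bigcup_i M_i\subseteq M'\subseteq\bigcup_i M_i^U .$$

By categoricity we may take $M'=E(Q\cdot(\lambda_2+1))$. For $A\subseteq\lambda_2$ put $E_A=E(Q\cdot(A\cup\{\lambda_2\}))$, so $E_A\prec M'$.

Using $\lambda_1^+$-presentability, choose continuous increasing sequences $(i_\alpha)$ and $(A_\alpha)$ for $\alpha\le\lambda_1$, the first strictly increasing, with $|A_\alpha|\le\lambda_1$ and
$$M_{i_\alpha}\subseteq E_{A_{\alpha+1}},\qquad E_{A_\alpha}\subseteq M_{i_{\alpha+1}}^U .$$
For the final terms $i$ and $A$ we get $M_i\subseteq E_A\subseteq M_i^U$. So $M_i$ is e.c. in $E_A$, hence in $M'$, hence in $M_{i+1}$. But $\|M_i\|=\lambda_1$ by Lemma 3.1(2), a contradiction.

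By Lemma 3.1(2), every object of size at least $\lambda_1$ is now e.c. So is every model of $T$, being elementary in a large ultrapower. Hence any embedding $M\subseteq N$ of models of $T$ extends to $M\subseteq N\subseteq M^U$. Induction on formulas gives (1).

The object of size $\lambda_1$ is $E(Q\cdot(\lambda_1+1))$, which satisfies $T$. Taking directed unions gives (2) with $\lambda_*=\lambda_1^{++}$.

For (3), let $\nu\ge\kappa$ and take a categoricity cardinal $\lambda\ge2^\nu+\lambda_*$. Let $I$ be the sum of $\lambda+1$ copies of a $\nu^+$-saturated dense order without endpoints of cardinality $2^\nu$. Then $I$ is $\nu^+$-saturated. So $E(I)$ is $\nu$-rich: realize a type in $E(I^U)$ and move its support into $I$. In any larger object, each subset of cardinality at most $\nu$ lies in an elementary copy of $E(I)$. ∎

## 4. Stable theories of cubes

An *$n$-cube* is a functor $X:\mathcal P([n])\to\mathcal K$, viewed as a many-sorted structure. We treat its maps as inclusions. Its *top* is $X([n])$. Its *boundary* $\partial X$ is the diagram of the other vertices, or the union of those vertices. We write $X|s$ for the restriction to $\mathcal P(s)$.

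In each direction $k$, the cube is a map $X^0\to X^1$ from its lower face to its upper face. By default $k$ is the last direction. Joins of cubes are computed vertexwise.

Order $\mathcal P([n])$ by $t<t'$ if $\min(t\triangle t')\in t'$. For a family $I=(I_t)_{t\subseteq[n]}$ of good orders, called *blocks*, put
$$F_n(I)(s)=E\Big(\sum_{t\subseteq s}I_t\Big).$$
With operations performed blockwise,
$$F_{n+1}(I,J)=\big(F_n(I)\to F_n(I+J)\big),\qquad F_n(I)^U=F_n(I^U).$$

Blockwise partial isomorphisms induce elementary maps. So all the $F_n(I)$ have the same complete theory $T_n$, and $T_0=T$. A model of $T_{n+1}$ is in particular an elementary pair of models of $T_n$.

Call a theory *stable* if there is no formula $\varphi$ and sequence $(a_i,b_i)_{i<\kappa}$ in a model such that $\varphi(a_i,b_j)$ holds for $i<j$ and fails for $i>j$. A type is *satisfiable in* $Z$ if each of its formulas is satisfied by a tuple from $Z$. For an elementary submodel $M$, write $A\downarrow_MB$ if $\operatorname{tp}(A/MB)$ is satisfiable in $M$.

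**Lemma 4.1.** *In a stable theory the following hold.*

1. *If $\operatorname{tp}(a/Zb)$ and $\operatorname{tp}(b/Z)$ are satisfiable in a set $Z$, then so is $\operatorname{tp}(b/Za)$. Moreover $\operatorname{tp}(ab/Z)$ is determined by $\operatorname{tp}(a/Z)$ and $\operatorname{tp}(b/Z)$.*
2. *Over elementary submodels, $\downarrow$ has symmetry, existence, uniqueness, base monotonicity and transitivity.*
3. *(Local character.) If $M\prec N$ and $(M_0,N_0)\prec(M,N)$ as pairs, then $N_0\downarrow_{M_0}M$.*

*Proof.* For ultrafilters $U,V$ on sets of short tuples, the quantifiers $\forall^Ux$ and $\forall^Vy$ commute. Indeed, if $\forall^Ux\forall^Vy\,\varphi$ and $\forall^Vy\forall^Ux\,\neg\varphi$, then $\kappa$-completeness lets us choose a forbidden sequence recursively.

For (1), let $U,V$ be ultrafilters on tuples from $Z$ whose limits are the two given types. For $\varphi$ over $Z$,
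$$\varphi(a,b)\iff\forall^Ux\,\forall^Vy\,\varphi(x,y)\iff\forall^Vy\,\varphi(a,y).$$
This proves (1), and with it symmetry and uniqueness.

Existence holds because any type over $M$ is realized in some $M^U$. Base monotonicity is trivial, and transitivity follows from existence and uniqueness. In (3), elementarity gives $M\downarrow_{M_0}N_0$, and we apply symmetry. ∎

**Proposition 4.2.** *For every $n$:*

- (a) *For each $\nu$, $F_n(I)$ is $\nu$-rich whenever all blocks have sufficiently large cardinality.*
- (b) *$T_n$ is stable. Over a set of cardinality $\nu=\nu^{<\kappa}$ it has at most $\nu$ types of short tuples.*
- (c) *A map $X\to Y$ of models of $T_{n+1}$ is elementary if it is elementary on the lower and upper faces and $X^1\downarrow_{X^0}Y^0$.*

*Proof.* Part (a) for $n=0$ is Proposition 3.2(3). Assume (a) for $n$.

*Proof of (b).* Embed the given set in a $\nu$-rich $F_n(I)$ whose blocks are $Q\cdot(\lambda+1)$. Such an order realizes at most $\nu$ cuts over a subset of cardinality $\nu$. Counting terms and positions of supports bounds the number of types by $\nu$.

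Suppose a forbidden sequence exists, and embed it in some $F_n(I)$. Since $\kappa$ is measurable, there is an infinite subsequence on which the terms, and the order patterns of increasing pairs of supports, are constant. The same pattern can be realized in good orders along any linear order $J$. Take $J$ of cardinality greater than $\nu$ with a dense subset of cardinality $\nu$. This gives too many types.

*Proof of (c), and of (a) for $n+1$.* Fix $\nu=\nu^{<\kappa}$. Consider pairs $P=(P^0,P^1)=F_{n+1}(I,J)$ whose blocks are above the threshold given by (a) for $n$ and $\nu$. Call a subpair $(M,A)$ *closed* if
$$M\prec P^0,\qquad A\prec P^1,\qquad |A|\le\nu,\qquad A\downarrow_MP^0 .$$
Elementary subpairs of cardinality at most $\nu$ are closed, by local character.

$(*)$ Let $(M,A)$ be closed. Let $M'\prec A'$ be models of cardinality at most $\nu$ with $M\prec M'$, $A\prec A'$ and $A\downarrow_MM'$. Then $(M',A')$ embeds over $(M,A)$ onto a closed subpair of $P$.

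To prove $(*)$, embed $M'$ in $P^0$ over $M$. Choose blockwise $I'\prec I$ of cardinality $\nu$ such that $M'\subseteq M'':=F_n(I')$ and $A\subseteq F_n(I'+J)$.

In the independent amalgam of $A'$ and $M''$ over $M'$ we have $A\downarrow_MM''$. By uniqueness, $AM''$ has the same type there as in $P^1$. So by richness we can embed $A'$ in $F_n(I'+J)$ over $AM'$, with $A'\downarrow_{M'}M''$.

Short subsets of $I$ can be moved into $I'$ while fixing $J$ and any given short subset of $I'$. Hence $P^0\downarrow_{M''}F_n(I'+J)$. Symmetry and transitivity give $A'\downarrow_{M'}P^0$, which proves $(*)$.

By $(*)$, the isomorphisms between closed subpairs of two such pairs $P,\tilde P$ form a back-and-forth system. They are therefore elementary. Since $P^U$ is again such a pair, $(*)$ also shows that $P$ is $\nu$-rich.

For (c), take $\nu\ge|Y|$ and embed $X\prec P$ and $Y\prec\tilde P$. Then $X$ is closed in both, so $X\to Y$ is elementary. ∎

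## 5. Free cubes

Fix $\nu=\nu^{<\kappa}\ge\lambda_*$. The notions in this section depend on $\nu$.

An elementary extension of $Y$ is *universal over* $Y$ if every elementary extension of $Y$ of cardinality at most $\nu$ embeds elementarily into it over $Y$.

A model $Y\models T_n$ of cardinality $\nu$ is a *limit over* a subset $Z$ if $Y=\bigvee_{k<\omega}Y_k$, where $Z\subseteq Y_0$, each $Y_k\prec Y$, and $Y_{k+1}$ is universal over $Y_k$. It is *free* if it is a limit over $\emptyset$.

A *limit map* is an elementary embedding whose codomain is a limit over its image. An elementary embedding followed by a limit map is a limit map.

Every ordinal below $\nu^+$ embeds in the lexicographic order $\nu^{<\omega}$. So there is a good order $L$ of cardinality $\nu$ in which every $Q\cdot\beta$, $\beta<\nu^+$, embeds. Put $H=L\cdot(\omega+1)$.

A model of $T_{m+k}$ can be regarded as a $k$-cube whose vertices are models of $T_m$, with elementary maps. We then speak of a $k$-cube *over $T_m$*, and understand its top and boundary accordingly.

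**Lemma 5.1.**

1. *If $Y,Y'$ are limits over $Z,Z'$, every elementary bijection $Z\to Z'$ extends to an isomorphism. In particular the free $n$-cube is unique up to isomorphism.*
2. *If each block $J_t$ has cardinality $\nu$ and contains a convex copy of $H$, then $F_n(J)$ is a limit over the elements supported outside these copies. Every model of $T_n$ of cardinality at most $\nu$ has a limit extension.*
3. *An $(n+1)$-cube $X\to Y$ is free if and only if $X$ is free and the map is a limit map.*
4. *The top of a free $k$-cube over $T_m$ is a limit over its boundary. If the boundary is mapped elementarily into a limit $N$ over its image, then replacing the top by $N$ gives a free cube.*
5. *Freeness is preserved by permuting directions and by passing to faces.*

*Proof.* (1) Amalgamation and universality give elementary maps $Y_0\to Y_1'\to Y_2\to\cdots$. The first extends the given map, and consecutive composites are inclusions. Take joins.

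(2) Inserting $L$ into a cut of each block produces a universal extension. Indeed, inserting $Q\cdot(\lambda+1)$ for large $\lambda$ produces a $\nu$-rich extension. An extension of cardinality $\nu$ embedded there uses at most $\nu$ copies of $Q$, and these can be moved into $L$.

Now write $H$ as the union of its suborders $L\cdot k+L$, and use that $E$ preserves directed colimits. For the last assertion, first embed the model in some $F_n(I)$ of cardinality $\nu$.

(3) The cube $F_{n+1}$ with all blocks $H$ is free and has the stated form, by (2). Apply (1).

(4) In $F_{m+k}$ with all blocks $H$, the boundary does not use the blocks indexed by sets containing $\{m+1,\dots,m+k\}$. Apply (2) and (1).

(5) A free square over $T_n$ has the form
$$M=F_n(I),\quad A=F_n(I+J),\quad B=F_n(I+K),\quad N=F_n(I+J+K+J'),$$
with all blocks $H$. Moving short subsets of $J$ into the end of $I$ shows $A\downarrow_MB$. Take an isomorphism $g:A\to B$ over $M$. By symmetry and uniqueness, $g\cup g^{-1}$ is elementary. By (1) and (4), it extends to an automorphism of $N$. So exchanging the last two directions preserves freeness.

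A permutation preserving free $n$-cubes preserves $T_n$. It therefore preserves limit maps, and so preserves free $(n+1)$-cubes by (3). Induction gives all permutations. The claim about faces now follows from (3). ∎

By (2), a subset of cardinality at most $\nu$ of a $\nu$-rich model lies in an elementary submodel that is a limit over it.

A *free chain* is a continuous chain $(X_i)_{i\le\delta}$, with $\delta<\nu^+$, in which $X_0$ is free and each $X_i\to X_{i+1}$ is a limit map. The blocks $H\cdot i+H$ give an example.

By (1) at successors and joins at limits, any isomorphism between the first terms of two free chains of equal length extends to the chains. Comparison with the example shows that **joins along free chains are free, and all maps $X_i\to X_j$ with $i<j$ are limit maps**. Faces of free chains are free chains.

**Lemma 5.2.** *Every isomorphism between the boundaries of two free $k$-cubes over $T_m$ extends to the tops. In particular it is elementary.*

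*Proof.* We use induction on $k$, for all $m$. For $k\le1$ use Lemma 5.1(1),(3).

For $k\ge2$, regard the cubes as $(k-1)$-cubes over $T_{m+1}$. By induction there is an isomorphism of the cubes that agrees with the given one except possibly at one boundary vertex. That vertex is the top $Y$ of the lower face $X^0$ in direction $m+1$.

So we may assume there is a single cube $X^0\to X^1$. The given map is then the identity on $\partial X^1$, together with an automorphism $g$ of $Y$ fixing $\partial X^0$.

Suppose $\varphi(z,y)\wedge\neg\varphi(z,gy)$ holds with $z$ in $\partial X^1$ and $y$ in $Y$. Since $X^0\prec X^1$ by Lemma 5.1(5), there is such a $z$ in $\partial X^0$, which is impossible. So the map is elementary. It extends by Lemma 5.1(1),(4). ∎

Applying this one vertex at a time gives the following.

**Corollary 5.3.** *Consider diagrams $X$ of models of $T_m$, indexed by a downward closed subset of $\mathcal P([k])$, such that every $X|s$ is free. Any isomorphism between two such diagrams on a smaller downward closed set extends to the whole diagrams. In particular, each such diagram can be completed to a free cube.*

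**Lemma 5.4.** *Let $X\to Y$ and $X\to Y'$ be elementary maps of free $k$-cubes over $T_m$. Any isomorphism $\partial Y\to\partial Y'$ over $\partial X$, together with the identity on $X$, is an elementary partial map between the tops.*

*Proof.* Take limit maps $Y\to Y_1$ and $Y'\to Y_1'$. Extend the isomorphism to $Y\cong Y'$ by Lemma 5.2, and then to $Y_1\cong Y_1'$. Its restriction to $\partial Y_1$, together with $\mathrm{id}_X$, is an isomorphism between the boundaries of the free $(k+1)$-cubes $X\to Y_1$ and $X\to Y_1'$. Apply Lemma 5.2 again. ∎

## 6. Continuity for free cubes

**Theorem 6.1.** *Let $(X_i)_{i\le\delta}$ be a free chain of $n$-cubes, with $\delta$ a limit ordinal, and let $Y\models T_n$. If a map $f:X_\delta\to Y$ is elementary on each $X_i$, $i<\delta$, then it is elementary.*

*Proof.* We use induction on $\delta$ for all $n$ simultaneously, and for fixed $\delta$ induction on $n$. The case $n=0$ is Proposition 3.2(1).

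For dimension $n+1$, write $X_i=(M_i\to A_i)$ and $Y=(B\to N)$. All cubes below are regarded as cubes over $T_n$.

Replace $Y$ by an elementary submodel of cardinality $\nu$ containing the image of $f$, and then by a limit extension. Each $f|X_i$, $i<\delta$, is now a limit map. By the case $n$, $f$ is elementary on $M_\delta$ and on $A_\delta$. Identify these with their images. By Proposition 4.2(c), it remains to prove
$$A_\delta\downarrow_{M_\delta}B .$$
We do so by building a long sequence, independent over $M_\delta$, of realizations of $\operatorname{tp}(A_\delta/B)$.

A *ladder* $(D,N',g)$ consists of a free chain $(M_i\to D_i)_{i\le\delta}$, an extension $B\to N'$, and a map $g:D_\delta\to N'$ over $M_\delta$. We require that each square $(M_i\to D_i)\to(B\to N')$, $i<\delta$, is free. Thus $(A,N,f)$ is a ladder.

**Claim.** Given a ladder $(D,N',g)$, there are a free chain of squares $S_i=(M_i,A_i,D_i,D_i^+)$ for $i\le\delta$, a square $R=(B,N,N',N^+)$, and a map $h:D^+_\delta\to N^+$ extending $f$ and $g$, such that the 3-cube $S_i\to R$ is free for every $i<\delta$.

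*Proof of the claim.* Take any free chain of squares of length $\delta$. By Corollary 5.3 at successors and joins at limits, its chain of boundaries is isomorphic to $(M_i,A_i,D_i)_{i\le\delta}$. This gives the $S_i$.

For $i<\delta$, let $\Delta_i$ be the diagram with the seven vertices $M_i,A_i,D_i,D_i^+,B,N,N'$. Its three faces are free. So it is the boundary of a free 3-cube, which is unique over $\Delta_i$ by Lemma 5.2.

Fix a $\nu$-rich $C\models T_n$. We construct compatible maps $\Delta_i\to C$ that are elementary with respect to these free completions. For $i=0$, use richness.

At a successor step, let $S_{i+1}\to R'$ be the free completion of $\Delta_{i+1}$. The composite $S_i\to R'$ is a free completion of $\Delta_i$. So the map on $\Delta_i$ is an elementary partial map from the top of $R'$ to $C$. Extend it to that top, and restrict to $\Delta_{i+1}$.

At a limit $i<\delta$, joins give a map $\Delta_i\to C$. Choose a limit $N^+\prec C$ over its image, and put $R=(B,N,N',N^+)$. By Lemma 5.1(4), $S_j\to R$ is free for every $j<i$.

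The induction hypothesis, for length $i$ and dimension $n+2$, shows that $S_i\to R$ is elementary. Lemma 5.4 compares this map with the free completion of $\Delta_i$, and shows that $\Delta_i\to C$ is elementary.

Finally take joins at $\delta$, and let $N^+\prec C$ be a limit over the whole image. Lemma 5.1(4) proves the claim.

Limit maps compose, so $(D^+,N^+,h)$ is again a ladder. Iterate the claim, starting from $(A,N,f)$ and taking joins at limits. This gives triples $(D^\xi,N^\xi,g^\xi)$ for $\xi\le\kappa^+$.

These remain ladders at limit stages $\xi$. Continuity in $i$ holds because joins commute. For each $i<\delta$, the chains
$$(D_i^\eta\to D_{i+1}^\eta)_{\eta\le\xi}\qquad\text{and}\qquad(D_i^\eta\to N^\eta)_{\eta\le\xi}$$
are free, since their steps are faces of the free 3-cubes $S_i\to S_{i+1}$ and $S_i\to R$. So the maps to their last terms from $(M_i\to M_{i+1})$ and from $(M_i\to B)$ are limit maps. By Lemma 5.1(3),(5), the required squares are free.

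By the case $n$, each $g^\xi:D^\xi_\delta\to N^\xi$ is elementary. So we may work inside $N^{\kappa^+}$. Step $\xi$ supplies a copy $A^\xi\subseteq D_\delta^{\xi+1}$ of $A_\delta$ with
$$\operatorname{tp}(A^\xi/B)=\operatorname{tp}(A_\delta/B),\qquad A^\xi\downarrow_{M_\delta}D_\delta^\xi .$$
The second assertion holds because $S_\delta$ is free.

Let $b$ be a short tuple from $B$. By local character, $b\downarrow_{D^\xi_\delta}D_\delta^{\kappa^+}$ for some $\xi<\kappa^+$. Symmetry and transitivity give $A^\xi\downarrow_{M_\delta}b$. Hence $A_\delta\downarrow_{M_\delta}b$. ∎

**Corollary 6.2.** *Theorem 6.1 holds for any continuous elementary chain $(X_i)_{i\le\delta}$ of free cubes with $\delta<\nu^+$.*

*Proof.* By Proposition 4.2(a), choose $U$ such that every $X_i^U$ is $\nu$-rich. Build a free chain $G_i\prec X_i^U$ with $X_i\subseteq G_{i+1}$. Theorem 6.1 guarantees elementarity at limit stages. Then $X_\delta\subseteq G_\delta\prec X_\delta^U$, and $f^U|G_\delta$ is elementary by Theorem 6.1. ∎

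From now on, boundaries are taken over $T_0$. A *cocone* $\partial X\to N$ is a compatible family of embeddings of the vertices into a model $N$ of $T$. It is *elementary* if it preserves formulas, evaluated in the top of $X$ and in $N$.

**Proposition 6.3.** *Let $(X_i)_{i\le\delta}$ be a free chain of $n$-cubes, with $\delta$ a limit ordinal. A cocone $f$ on $\partial X_\delta$ that is elementary on each $\partial X_i$, $i<\delta$, is elementary.*

*Proof.* Call a chain of $n$-cubes a *$k$-chain* if its first term is free, the face $\{s:s\supseteq\{k+1,\dots,n\}\}$ runs through a free chain, and all other vertices are constant.

By uniqueness of free chains, a $k$-chain is isomorphic to a chain $F_n(I_i)$ in which the blocks indexed by that face are $H\cdot i+H$ and the others are $H$. It is therefore a continuous elementary chain of free cubes.

We prove the assertion for $k$-chains by induction on $k$. For $k=0$ the boundary is constant. The case $k=n$ is the proposition.

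For $k>0$, write $X_i=(X_i^0\to X_i^1)$ in direction $k$. For fixed $i<\delta$, the cubes $(X_i^0\to X_j^1)_{i\le j\le\delta}$ form a $(k-1)$-chain. So $f$ is elementary on the boundary of the free cube $X_i^0\to X^1_\delta$.

We may assume that the target $N$ is a limit over the image of $f$. Let $Y$ be the $(n-1)$-cube with boundary $f(\partial X_\delta^1)$ and top $N$. By Lemma 5.1(4), each $f:X_i^0\to Y$ is a free cube, and hence an elementary map.

By Corollary 6.2, $f:X^0_\delta\to Y$ is elementary. Now apply Lemma 5.4 to this map and to $X_\delta^0\to X_\delta^1$. ∎

## 7. Continuity for independent cubes

From now on a *model*, without qualification, is an object of cardinality at least $\lambda_*$. Vertices of cubes are models. Joins of models are models.

A *positive formula* for $n$-cubes has the form $\exists z\,\varphi(x,z)$. Here each variable ranges over a designated vertex, and $\varphi$ is a formula in the vocabulary of $T$, evaluated in the top. By Proposition 3.2, maps of cubes preserve positive formulas. A map is *pure* if it also reflects them.

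Elementary maps are pure. Pure maps compose and restrict to faces. If $gf$ is pure, then so is $f$.

A cube is *independent* if, in every direction, the map from the lower face to the upper face is pure. Variables ranging over the top can be absorbed into $\varphi$, so enlarging or shrinking the top does not affect independence. A square $(M,A,B,N)$ is independent exactly when $A\downarrow_MB$. Faces and elementary subcubes of independent cubes are independent.

**Lemma 7.1.** *A pure map $X\to Y$ of free $n$-cubes is elementary.*

*Proof.* We use induction on $n$, the case $n=0$ being known. Take a limit map $Y\to Y_1$. It suffices to show that the cube $X\to Y_1$ is free.

By induction, $X|s\to Y_1|s$ is a limit map for each proper $s$. Let $(W_\xi)_{\xi\le\nu}$ be a free chain with $W_0=X$. By Corollary 5.3 and Lemma 5.2 there is an isomorphism $e:Y_1\to W_1$ fixing $\partial X$. By Lemma 5.1(4), it suffices to show that $e|\partial Y_1$, together with $\mathrm{id}_X$, is elementary.

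Suppose instead that $\varphi(z,b)$ and $\neg\varphi(ez,b)$ hold, with $z$ in $\partial Y_1$ and $b$ in the top of $X$. By purity, the types of $z$ and $ez$ over the top of $X$ are limits of ultrafilters $U_0,U_1$ on tuples from the corresponding vertices of $\partial X$. Let $p_0,p_1$ denote their limit types over larger sets. These types are invariant under elementary maps fixing $\partial X$.

The types $p_0,p_1$ agree over $\partial X$. Since $X\prec W_\xi$, Lemma 4.1(1) shows that they agree over $\partial W_\xi$. The common type is realized in $\partial W_\xi^{U_0}$. By universality it is realized by some $z_\xi$ in $\partial W_{\xi+1}$.

Let $C$ be a $\nu$-rich model containing the top of $X$. For each $\eta\in2^\nu$, recursively build an elementary map $f_\eta:\partial W_\nu\to C$ over $\partial X$ such that $f_\eta(z_\xi)$ realizes $p_{\eta(\xi)}$ over $b\cup f_\eta(\partial W_\xi)$. Invariance and richness give the successor steps. Proposition 6.3 gives the limit steps.

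Then $\varphi(f_\eta z_\xi,b)$ holds if and only if $\eta(\xi)=0$. Pulling back the type of $b$ gives $2^\nu$ types over $\partial W_\nu$. This contradicts Proposition 4.2(b). ∎

**Lemma 7.2.** *Let $X\to Y$ be a pure map of $m$-cubes, and suppose that $X$ has a pure map to a model of $T_m$. If $(X\to Y)\prec(X'\to Y')$, then the map of $(m+1)$-cubes $(X\to X')\to(Y\to Y')$ is pure.*

*Proof.* Otherwise there are a positive $\psi$ and tuples $a\in Y$, $c\in X'$ such that $Y'\models\psi(a,c)$, but $X'\models\neg\psi(a',c)$ for all $a'\in X$. We choose $a_j,c_j\in X$ for $j<\kappa$, keeping $Y\models\psi(a,c_j)$.

By purity, choose $a_j$ with $X\models\psi(a_j,c_l)$ for all $l<j$. By elementarity, with $c$ as witness, choose $c_j$ with $Y\models\psi(a,c_j)$ and $X\models\neg\psi(a_l,c_j)$ for all $l\le j$.

A pure map carries this sequence to a model of $T_m$, contradicting stability. ∎

**Theorem 7.3.** *For every $n$:*

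- (a) *Every independent $n$-cube has a pure map to a model of $T_n$.*
- (b) *Let $\delta$ be a limit ordinal and $(X_i)_{i<\delta}$ an increasing chain of independent $n$-cubes with common top $N$. Suppose that $X_i|s\to X_j|s$ is pure for all $i<j$ and all proper $s$. Then a cocone $f:\bigvee_i\partial X_i\to\tilde N$ that is elementary on each $\partial X_i$ is elementary.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. We enlarge the whole configuration until the cubes are free. The same construction applied to a single cube proves (a).

Let $\mathbf X$ be the many-sorted structure consisting of all the $X_i$, the model $\tilde N$, the inclusions, and the restrictions of $f$. Choose $\nu=\nu^{<\kappa}$ above its cardinality and above $\delta$.

*Extension step.* Suppose we are given at most $\nu$ reducts $Y$ of $\mathbf X$, each a model or a free cube. Then there is $\mathbf X'\succ\mathbf X$ of cardinality $\nu$ in which each $Y\to Y'$ is a limit map.

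To see this, take $U$ making every $Y^U$ $\nu$-rich. Build an increasing $\kappa$-chain of elementary substructures of $\mathbf X^U$ of cardinality $\nu$ containing $\mathbf X$. For each $Y$, interleave it with a free chain of elementary submodels of $Y^U$ containing $Y$, using Theorem 6.1 at limits. The union is the required $\mathbf X'$.

*Making the cubes free.* A *$k$-layer* of $X_i$ is a face $u\mapsto X_i(u\cup v)$, where $u\subseteq[k]$ and $v\subseteq\{k+1,\dots,n\}$ is fixed. First use the extension step to make all vertices, that is all $0$-layers, free.

Then, for $k=1,\dots,n$, apply the extension step to the $(k-1)$-layers. Replace $X_i(s)$ by $X_i'(s)$ when $k\in s$, and leave the other vertices unchanged. Replace $\tilde N$ by $\tilde N'$. Each such stage has the following properties.

- The old cube is pure in the new one, which lies between it and an elementary extension.
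- The extended cocone is elementary on each new $\partial X_i$.
- The new cubes are independent. In direction $k$ this follows by composition. In the other directions it follows from Lemma 7.2, whose hypothesis is (a) in dimension $n-1$.
- The maps $X_i|s\to X_j|s$ remain pure for proper $s$. They are unchanged if $k\notin s$, and Lemma 7.2 applies if $k\in s$.
- The new $k$-layers are free. Indeed, the old map between two $(k-1)$-layers adjacent in direction $k$ is elementary by Lemma 7.1, and we have composed it with a limit map.

This proves (a). For (b), we may now assume that the $X_i$ are free. By Lemma 7.1, the maps $X_i|s\to X_j|s$ are elementary for proper $s$.

*Making the chain free.* Take $U$ making every $X_i^U$ $\nu$-rich. We build a continuous chain of boundary diagrams $G_i\subseteq\partial X_i^U$ with $G_i|s\prec X_i^U|s$ for proper $s$.

At a non-limit $i$, choose a free elementary subcube of $X_i^U$ containing $X_i$ and the earlier $G_j$. Let $G_i$ be the boundary of a limit over it, chosen elementary in $X_i^U$. The step from the previous diagram is then a limit map on every proper face. At limits take joins, and apply Theorem 6.1 to the faces. Put $G_\delta=\bigvee_iG_i$.

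By Corollary 5.3, $(G_i)_{i\le\delta}$ is isomorphic to the chain of boundaries of a free chain $(W_i)_{i\le\delta}$. Inclusion and $f^U$ give cocones from $\partial W_\delta$ to $N^U$ and to $\tilde N^U$.

By Lemma 5.2, both cocones are elementary at every non-limit stage. By Proposition 6.3, both are elementary. Since $G_\delta$ contains $\bigvee_i\partial X_i$, the cocone $f$ is elementary. ∎

**Corollary 7.4.** *Inside some model, let $M\subseteq B$ be models and let $(N_t)$ be a directed family of models containing $M$. If $B\downarrow_MN_t$ for all $t$, then $B\downarrow_M\bigvee_tN_t$.*

*Proof.* By induction on the cardinality of the directed set, it suffices to treat chains. Take a copy $B'$ of $B$ over $M$ with $B'\downarrow_M\bigvee_t N_t$. By uniqueness, $B\mapsto B'$ is elementary over each $N_t$. Apply Theorem 7.3(b) to the squares with boundaries $(M,B,N_t)$. ∎

## 8. There are no orthogonal types

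Fix an inaccessible $\theta>\lambda_*$. *Small* means of cardinality less than $\theta$. *Saturated* means $\rho$-rich for all $\rho<\theta$. We work in a model $\mathfrak C$ rich enough for all the sets considered.

A model $N\supseteq Z$ is *atomic over* $Z$ if for each small tuple $b$ in $N$ there is a small $D\subseteq Z$ such that $\operatorname{tp}(b/D)$ has a unique extension to $Z$.

**Lemma 8.1.** *If $X$ is an independent cube and $Z=\partial X$ has cardinality at most $\theta$, then there is a saturated model of cardinality $\theta$ atomic over $Z$.*

*Proof.* We use continuous chains $(Z_i)$ whose non-limit terms are boundaries of increasing small elementary subcubes of $X$. By Theorem 7.3(b), compatible elementary maps on the earlier terms induce an elementary map on each limit term.

*Density.* We claim that any type $p$ of a small tuple over a small $D\subseteq Z$ extends to a type, over a small subset of $Z$, that has a unique extension to $Z$.

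Suppose not. Let $b$ realize $p$, and take $\rho=\rho^{<\kappa}<\theta$ above $|b|+|D|+\lambda_*$. Let $\chi$ be least with $2^\chi>2^\rho$. Then $\chi\le2^\rho=2^{<\chi}$.

We build a chain $Z_i\supseteq D$, for $i\le\chi$, of cardinality at most $2^\rho$. We also build a tree of elementary maps $f_\eta:Z_i\to\mathfrak C$ over $D$, for $\eta\in2^i$.

At a node $\eta$, the type $f_\eta^{-1}\operatorname{tp}(b/f_\eta Z_i)$ extends $p$, so it has two distinct extensions to $Z$. Choose $Z_{i+1}$ on which they differ, for all $\eta\in2^i$ at once. Extend $f_\eta$ in two ways, so that the type of $b$ pulls back to these two extensions. At limits take joins.

We obtain $2^\chi$ types of tuples of length at most $\rho$ over $Z_\chi$. By Proposition 4.2(b) there are at most $(2^\rho)^\rho=2^\rho$ such types. This proves density.

*Construction.* We build a continuous chain of small models $Y_\alpha$, for $\alpha<\theta$, with compatible elementary inclusions $Z_\alpha\subseteq Y_\alpha$.

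Given $Y_\alpha$, use density to embed it in $\mathfrak C$ over $Z_\alpha$ so that its type over some small subset of $Z$ has a unique extension to $Z$. Let $Z_{\alpha+1}$ contain that subset and the next element of an enumeration of $Z$. Let $Y_{\alpha+1}$ contain $Z_{\alpha+1}$ and this copy of $Y_\alpha$, and realize all types of $|Y_\alpha|$-tuples over the copy. At limits take joins of the abstract chains.

The union of the $Y_\alpha$ is saturated and contains $Z$ elementarily. Each $\operatorname{tp}(Y_\alpha/Z_{\alpha+1})$ has a unique extension to $Z$. Embed the union in $\mathfrak C$ over $Z$. ∎

A finite family of tuples is *independent over* $M$ if each member is independent from the union of the others. Since ultrafilter quantifiers commute, it suffices that each member is independent from its predecessors in some ordering.

**Lemma 8.2.** *Let $M$ be saturated, and let $(a_k)_{k\in w}$ be a finite family of small tuples independent over $M$. Let $\mathcal D\subseteq\mathcal P(w)$ be nonempty and downward closed. Let $(N_t)_{t\in\mathcal D}$ be saturated models such that $N_\emptyset=M$ and, for $t\ne\emptyset$, $N_t$ is atomic over*
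$$Z_t=\bigcup_{u\subsetneq t}N_u\cup\bigcup_{k\in t}a_k .$$
*Put $N_{\mathcal D}=\bigcup_{t\in\mathcal D}N_t\cup\bigcup_{k\in w}a_k$. Then for each $k\in w$, every small subset of $N_{\mathcal D}$ has an elementary map $r$ which, where defined,*

- *sends $a_k$ into $M$ and each $N_t$ into $N_{t\setminus\{k\}}$;*
- *fixes $a_l$ for $l\ne k$, and fixes $N_t$ for $k\notin t$.*

*Proof.* Call such an $r$ a *$k$-retraction*. We use induction on $|\mathcal D|$.

Suppose $\mathcal D=\{\emptyset\}$. Choose a small model $M_1\subseteq M$ containing the given elements of $M$, with $(a_l)_{l\in w}\downarrow_{M_1}M$. Send $a_k$ to a realization of $\operatorname{tp}(a_k/M_1)$ in $M$. Both tuples are independent from $(a_l)_{l\ne k}$ over $M_1$, so this map is elementary by uniqueness.

Now add to $\mathcal D$ a set $t$ all of whose proper subsets lie in $\mathcal D$. By composing $l$-retractions for $l\notin t$, any small subset of $N_{\mathcal D}$ maps elementarily into $Z_t$, fixing its intersection with $Z_t$. Hence a type over a small $D\subseteq Z_t$ with a unique extension to $Z_t$ has a unique extension to $N_{\mathcal D}$.

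Given a small $b\subseteq N_t$, take such a $D$ for the type of $b$. Take a $k$-retraction $r$ on the given subset of $N_{\mathcal D}$ together with $D$. If $k\notin t$, then $r$ fixes $D$, and we put $r(b)=b$. If $k\in t$, then $r(D)\subseteq N_{t\setminus\{k\}}$, and we let $r(b)$ realize $r(\operatorname{tp}(b/D))$ in that saturated model. In both cases the extended map is elementary, by the uniqueness just proved. ∎

**Theorem 8.3.** *Let $M$ be saturated. Let $A_0\subsetneq A$ and $B_0\subsetneq B$ be small models with $A_0,B_0\subseteq M$, $A\downarrow_{A_0}M$ and $B\downarrow_{B_0}M$. Then some copy of $B$ over $M$ is not independent from $A$ over $M$.*

*Proof.* Suppose that every copy is independent from $A$ over $M$. We first deduce the following.

$(\dagger)$ Let $M^+\supseteq A_0B_0$ be any model. Let $A'$ and $B'$ be copies of $A$ over $A_0$ and of $B$ over $B_0$, with $A'\downarrow_{A_0}M^+$ and $B'\downarrow_{B_0}M^+$. Then $B'\downarrow_{B_0}A'M^+$.

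It suffices to treat small $M^+$. Move the configuration over $A_0B_0$ so that $M^+\subseteq M$ and $A'B'\downarrow_{M^+}M$. By uniqueness, $A'$ and $B'$ are now copies of $A$ and $B$ over $M$. So $B'\downarrow_MA'$, and transitivity gives $(\dagger)$.

Since $(\dagger)$ does not mention $M$, we may assume $|M|=\theta$. Take $\lambda$ such that all models of cardinality at least $\lambda$ are $\theta$-rich. Choose copies $a_k$, $k<\lambda$, of $A$ over $M$, each independent over $M$ from its predecessors.

We construct saturated models $N_t$ of cardinality $\theta$ for finite $t\subseteq\lambda$, with $N_\emptyset=M$ and $N_t$ atomic over $Z_t$. For $t=\{k\}$, apply Lemma 8.1 to the square with boundary $(A_0,a_k,M)$. For $|t|\ge2$, the retractions of Lemma 8.2 show that $(N_u)_{u\subsetneq t}$ is the boundary of an independent cube. So Lemma 8.1 applies again.

Let $B'$ be any copy of $B$ over $M$. We show $B'\downarrow_MN_t$ by induction on $|t|$, the case $t=\emptyset$ being trivial.

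Write $t=u\cup\{k\}$ with $k\notin u$. We have $B'\downarrow_MN_u$ by induction, and $a_k\downarrow_MN_u$ by Lemma 8.2. By $(\dagger)$, $B'\downarrow_MN_ua_k$. Thus $B'$ and the $a_l$, $l\in t$, form an independent family over $M$. Apply Lemma 8.2 with $\mathcal D=\mathcal P(t)$ and an extra index for $B'$. The retractions for that index give $B'\downarrow_MN_t$.

Put $N=\bigvee_tN_t$. By transitivity and Corollary 7.4, every copy $B'$ of $B$ over $M$ satisfies $B'\downarrow_{B_0}N$. But $|N|\ge\lambda$, so $N$ is $\theta$-rich and contains such a copy. This forces $B'=B_0$, a contradiction. ∎

## 9. Proof of Theorem A

Choose a categoricity cardinal $\mu_0>\theta$ such that all models of cardinality at least $\mu_0$ are $\theta$-rich. Let $\|M\|=\mu>\mu_0$. Let $M_0\subseteq M$ be a model with $|M_0|\ge\mu_0$ and $\|M_0\|<\mu$.

**Step 1. $M$ realizes every type of a short tuple over $M_0$.**

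Suppose that $c$, in an extension $W_0$ of $M_0$, realizes a type omitted in $M$. Put $\nu=\lambda_*$. For $i<\nu^+$ we build:

- a continuous chain of models $M_i\subseteq M$ of size at most $\|M_0\|+\theta$;
- a continuous chain of models $W_i\supseteq M_i$;
- increasing sets $B_i\subseteq W_i$ of cardinality $\nu$ containing $c$, with unions at limits.

At a non-limit $i$, once $M_i$ and $W_i$ are chosen, we use local character to choose $B_i$ so that
$$B_i\text{ and }B_i\cap M_i\text{ are models, and }B_i\downarrow_{B_i\cap M_i}M_i. \tag{1}$$
Condition (1) then also holds when $\operatorname{cf}i=\kappa$, because the joins there are $\kappa$-directed unions.

At such an $i$ we have $B_i\not\subseteq M_i$, since the type of $c$ is omitted. Also $M_i\ne M$, by size. So there is a small model $A\subseteq M$ with $A\not\subseteq M_i$, such that $A\cap M_i$ is a model and $A\downarrow_{A\cap M_i}M_i$.

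Choose $M_{i+1}\supseteq M_i\cup A$. By Theorem 8.3, there is an amalgam $W_{i+1}$ of $W_i$ and $M_{i+1}$ over $M_i$ in which $B_i$ is not independent from $A$ over $M_i$. At all other $i$, put $M_{i+1}=M_i$ and $W_{i+1}=W_i$.

Work in $\bigcup_iW_i$, and let $M_\infty=\bigcup_iM_i$. By local character, each short tuple is independent from $M_\infty$ over some $M_j$. Each $B_i$ has only $\nu$ short tuples. Closing off, we find $i$ of cofinality $\kappa$ with $B_i\downarrow_{M_i}M_\infty$. This contradicts the construction.

**Step 2. Every extension $N\supseteq M_0$ of size less than $\mu$ embeds in $M$ over $M_0$.**

Write $N$ as the join of $\sigma$-presentable subobjects $c_j$, $j<\rho$, where $\|M_0\|+\kappa\le\rho<\mu$. Each $c_j$ is a short tuple. We build a continuous chain $M_j\subseteq M$ of size at most $\rho$, and a continuous chain $N_j\supseteq M_j$ with $N_0=N$.

At stage $j$, use Step 1 to realize $\operatorname{tp}(c_j/M_j)$ by a tuple $c'$ in $M$. Choose $M_{j+1}\supseteq M_j\cup c'$. Amalgamate it with $N_j$ over $M_j$, identifying $c_j$ with $c'$, to obtain $N_{j+1}$.

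In $N_\rho$, the subobject $M_\rho$ contains every $c_j$. It therefore contains their join $N$.

**Step 3. Uniqueness.**

Let $M$ and $M'$ have size $\mu$. Each is a join of $\mu$ many $\sigma$-presentable subobjects. By Lemma 3.1 and categoricity in $\mu_0$, they have isomorphic subobjects of size $\mu_0$.

Extend this isomorphism back and forth for $\mu$ steps, using Step 2 at successors and joins at limits. Keep the size at stage $\alpha$ at most $\mu_0+|\alpha|$, and include every generating subobject on each side at some stage. The join of these maps is an isomorphism $M\cong M'$.

The object $E(\mu)$ has size $\mu$. Hence $\mathcal K$ is categorical in every $\mu>\mu_0$. ∎

For the Corollary, the category of a metric AEC is accessible and has directed colimits, and its morphisms are monomorphisms. Its large sizes are density characters [LR, §3]. So Theorem A and its uniform version apply.
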